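\documentclass[11pt,twoside]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsthm,amsmath,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{dfn*}{Definition}
\newtheorem*{lapp}{Lattice approximation problem}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\co}{\mathcal O}
\newcommand{\ca}{\mathcal A}
\newcommand{\ce}{\mathcal E}
\newcommand{\cx}{\mathcal X}
\newcommand{\cp}{\mathcal P}
\newcommand{\gp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
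\newcommand{\covol}{\operatorname{covol}}
\def\defin#1{\textbf{\emph{#1}}}

\begin{document}

\title[Mod $p$ homology growth of lattices and of generic groups]{Mod $p$ homology growth of lattices in hyperbolic buildings and of generic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the lattice approximation problem for homology with finite coefficients has a negative answer in simple locally compact groups. The groups are automorphism groups of Fuchsian buildings. All their $\ell^2$-Betti numbers vanish, and yet they contain Farber sequences of torsion free cocompact lattices whose first homology mod $p$ grows linearly with the covolume. The same phenomenon occurs in hyperbolic free-by-cyclic groups, and it is generic: it occurs in almost every group with two generators and a fixed positive number of long relators. The cohomology classes are built from Siegel modular forms mod $p$ and are supported on branched walls.
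\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $G$ be a unimodular locally compact second countable group with a fixed Haar measure, and let $\cp$ be a numerical invariant of countable groups. We are mainly interested in the minimal number of generators $d(\Gamma)$ and in the Betti numbers $b_i(\Gamma;\mathbb F)$ over a field $\mathbb F$. Carderi \cite{Car} formulated the following problem.

\begin{lapp}
Given lattices $\Gamma_n$ of $G$ whose covolumes go to infinity, decide whether $\cp(\Gamma_n)/\covol(\Gamma_n)$ has a limit and whether this limit is determined by $G$.
\end{lapp}

One restricts the problem to sequences for which $G/\Gamma_n$ looks locally like $G$.

\begin{dfn*}
Let $U\subseteq G$ be a relatively compact neighborhood of the identity. Call a coset $g\Gamma$ \textit{$U$-thick} if $g\Gamma g^{-1}$ meets $U$ only in the identity. A sequence of lattices is \textit{Farber} if, for every $U$, the proportion of $U$-thick points of $G/\Gamma_n$ tends to $1$. It is \textit{nowhere thin} if, for some $U$, all points of all the $G/\Gamma_n$ are $U$-thick.
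\end{dfn*}

For rational Betti numbers the answer is positive and the limit is the $\ell^2$-Betti number $\beta_i(G)$. This goes back to L\"uck \cite{Luc94} for discrete groups. It was proved in \cite{ABB} for semisimple Lie groups and in \cite{PST} for totally disconnected groups, and \cite{Car} gives a common proof for nowhere thin Farber sequences. The rank of the abelianization and the homology with coefficients in a finite field are mentioned in \cite{Car} as further cases of the problem. For discrete groups, the corresponding conjectures in positive characteristic are discussed in \cite{Luc16}.

There are many positive results for these invariants. They grow sublinearly in degree one in higher rank \cite{AGN,FMW,Slu}, in low degrees for many non-uniform arithmetic groups \cite{ABFG}, and in all degrees for polynomially growing free-by-cyclic groups \cite{AGHK}. For right-angled Artin groups the limit can depend on the characteristic, but it does not depend on the residual chain \cite{AOS}. For every virtually special group, the normalized Betti numbers over any field converge along the directed set of \textit{all} finite index subgroups, see \cite[Corollary A.1]{Chen}. In the other direction, a recent preprint \cite{OAI} constructs an amalgam without fixed price.

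Our first theorem gives a negative answer to the problem in a classical family of simple groups. For an even number $q$, let $X_q$ be the right-angled Fuchsian building \cite{Bou} whose chambers are $q$-gons and in which the sides of a chamber lie alternately in $q$ and in $q-2$ chambers.

\begin{thm*}[Theorem \ref{thm:building}]
Let $q\geq 198$ be even and let $G$ be the group of type preserving automorphisms of $X_q$. Then $G$ is simple and compactly generated, and $\beta_i(G)=0$ for every $i$. There are a prime $p$ and two nested, nowhere thin Farber sequences $\{\Gamma_n\}_n$ and $\{\Delta_n\}_n$ of torsion free cocompact lattices of $G$ such that
\[\liminf_n\frac{b_1(\Gamma_n;\fp)}{\covol(\Gamma_n)}>0\qquad\text{and}\qquad\lim_n\frac{d(\Delta_n)}{\covol(\Delta_n)}=0.\]
One can take any prime $p\geq 17$ with $12p-6\leq q\leq p^3+1$.
\end{thm*}

We have $b_1(\Gamma;\fp)\leq d(\Gamma^{\mathrm{ab}})\leq d(\Gamma)$. So for each of these three invariants the asymptotic behavior depends on the sequence, and interlacing the two sequences destroys convergence. These sequences satisfy all the hypotheses under which \cite{Car} proves convergence over $\bq$.

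\subsection*{The case of discrete groups}

A \textit{residual chain} of a group is a decreasing sequence of finite index normal subgroups with trivial intersection.

\begin{dfn*}
A \textit{$p$-linear chain} of $\Gamma$ is a residual chain $\{\Gamma_n\}_n$ of some finite index subgroup of $\Gamma$ such that $\liminf_n b_1(\Gamma_n;\fp)/[\Gamma:\Gamma_n]>0$.
\end{dfn*}

If $\Gamma$ is finitely presented and $\beta_1(\Gamma)=0$, then the rational first Betti numbers of such a chain are sublinear, so the $p$-torsion of the first homology grows exponentially. This can happen in groups which fiber over $\bz$.

\begin{thm*}[Corollary \ref{crl:fbc}]
For every prime $p\geq 17$ there is a hyperbolic group $F\rtimes\bz$, with $F$ free of finite rank, which has a residual chain along which $b_1(\,\cdot\,;\fp)$ grows linearly with the index.
\end{thm*}

No special design of the group is needed. Among two-generator groups with few relators, dependence on the chain is the rule.

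\begin{thm*}[Theorem \ref{thm:generic}]
Fix $m\geq 1$. Let $r_1,\ldots,r_m$ be independent uniformly random cyclically reduced words of length $\ell$ in $x,y$, and let $\Gamma=\langle x,y\mid r_1,\ldots,r_m\rangle$. With probability tending to $1$ as $\ell\to\infty$ the following hold.
\begin{itemize}
\item $\beta_1(\Gamma)=0$, and $\Gamma$ has a residual chain with $d(\Delta_n)/[\Gamma:\Delta_n]\to 0$.
\item $\Gamma$ has a $p$-linear chain for every prime $p$ between $\ell^{0.34}$ and $\ell^{0.49}$.
\end{itemize}
\end{thm*}

The case $m=1$ is that of a generic two-generator one-relator group. All three theorems come from one criterion for hyperbolic virtually special groups, Theorem \ref{thm:criterion}.

The method has limits. It does not treat the primes $p\leq 13$, and for a given group it gives only a finite range of primes. It also gives nothing for lattices of Lie groups. In particular we do not decide whether mod $p$ homology can grow linearly along a Farber sequence of hyperbolic $3$-manifolds.

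\subsection*{Sketch of the proof}

Consider a bipartite graph with an unknown at each vertex of the first kind and a linear equation at each vertex of the second kind. Assume that there are many more equations than unknowns. Over $\bq$, if the graph is biregular and has large girth, then the space of solutions is negligible. We construct towers of such graphs in which the space of solutions over $\fp$ has linear dimension.

The unknowns are the superspecial points of the moduli space of abelian threefolds in characteristic $p$. These points lie on rational curves, the families of Moret-Bailly \cite{MB}. Each curve contains $p^2+1$ of the points and each point lies on $p^3+1$ of the curves. The incidence graph is a congruence quotient of a Bruhat--Tits tree. A Siegel modular form of weight $4$ has degree only $4(p-1)$ on each curve, so its values at any $4p-2$ points of a curve satisfy a linear equation. On the other hand such a form is determined by its values at the superspecial points, and the number of independent forms is proportional to the index of the level.

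The rest of the proof moves these solutions into a given $2$-complex. We look for a \textit{branched wall}: a graph which crosses some edges of the complex, enters every $2$-cell containing such an edge, and splits there into at least $4p-2$ branches. A solution of the system attached to this graph is a $1$-cocycle. A finite cover of the wall immerses in the arithmetic graph, and so it inherits a tower of covers with many solutions. If the fundamental group of the wall is quasiconvex and malnormal, then Wise's malnormal special quotient theorem extends this tower to a residual tower of the whole complex.

Several ingredients have a long history. Serre \cite{Ser} studied modular forms mod $p$ through their values at supersingular points, and Ghitza \cite{Ghi} did the same for Siegel modular forms. Codes obtained by evaluation at supersingular points are due to Tsfasman, Vl\u adu\c t and Zink \cite{TVZ}, and codes defined by local conditions on a graph are due to Tanner \cite{Tan}. Branched walls are modeled on the hypergraphs of Wise \cite{Wis04}.

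\section{Siegel modular forms and a code on a tree}

Throughout the paper $p\geq 17$ is a prime, $k$ is an algebraic closure of $\fp$, and
\[w\coloneqq 4p-2.\]

\subsection{The tree}

Let $E$ be a supersingular elliptic curve over $k$. Then $\co\coloneqq\operatorname{End}(E)$ is a maximal order in the quaternion algebra $D$ over $\bq$ ramified at $p$ and $\infty$. Let $\gp$ be its two-sided prime ideal over $p$, so that $\co/\gp=\mathbb F_{p^2}$. Equip the right vector space $D^3$ with the Hermitian form $h(u,v)=\sum_i\bar u_iv_i$. Its isometry group $\mathbf U$ is a $\bq$-form of $\mathrm{Sp}_6$. It is compact over $\mathbb R$ and has rank one over $\bq_p$.

We only consider right $\co$-lattices $L\subseteq D^3$ which agree with $\co^3$ at all primes other than $p$, and we write $L^\#$ for the dual of $L$ with respect to $h$. We call $L$ a \defin{point} if $L=L^\#$. We call $M$ a \defin{line} if $M^\#\gp\subseteq M\subseteq M^\#$ and $M^\#/M$ has dimension $2$ over $\mathbb F_{p^2}$. Let $P(M)$ be the set of points which contain $M$.

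The incidence graph $T$ of points and lines is the Bruhat--Tits building of $\mathbf U(\bq_p)$, see \cite{AN,Tit}. In particular it is a tree. The points of $P(M)$ correspond to the one-dimensional subspaces of $M^\#/M$, so there are $p^2+1$ of them. The lines contained in a point $L$ correspond to the isotropic one-dimensional subspaces of the Hermitian space $L/L\gp$, so there are $p^3+1$ of them.

For $n\geq 1$ put
\[\Lambda_n\coloneqq\{g\in \mathrm{GL}_3(\co[1/p])\colon g^*g=1,\ g\equiv 1 \bmod 3^n\}.\]
The group $\Lambda_1$ is torsion free, and its vertex stabilizers in $T$ are finite because $h$ is positive definite. So it acts freely on $T$. The quotient graphs $Y_n\coloneqq\Lambda_n\backslash T$ are finite, by finiteness of class numbers. The groups $\Lambda_n$ form a residual chain of $\Lambda_1$, and $[\Lambda_1:\Lambda_n]\leq 3^{21(n-1)}$ since $\mathbf U(\bz_3)\cong\mathrm{Sp}_6(\bz_3)$.

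The goal of this section is the following theorem.

\begin{thm}\label{thm:code}
There are a constant $\kappa>0$, a subspace $R_M\subseteq k^{P(M)}$ for every line $M$, and for every $n$ a space $C_n$ of $\Lambda_n$-invariant $k$-valued functions on the set of points, such that
\begin{enumerate}
\item $\dim C_n\geq \kappa\,[\Lambda_1:\Lambda_n]$ for all large $n$;
\item the restriction to $P(M)$ of any $f\in C_n$ lies in $R_M$;
\item $\dim R_M=w-1$, and a non-zero element of $R_M$ has at most $w-2$ zeros;
\item the family $\{R_M\}_M$ is $\Lambda_1$-invariant.
\end{enumerate}
\end{thm}

\subsection{Abelian threefolds}

We recall the description of superspecial abelian varieties by Hermitian lattices, see \cite[Section 2]{IKO}, \cite{Ghi} and \cite{AK}. To an $\co$-lattice $L$ one attaches, functorially, the superspecial abelian threefold $A_L\coloneqq L\otimes_\co E$. An inclusion $M\subseteq L$ induces an isogeny $A_M\to A_L$ whose kernel depends additively on $L/M$. If $L/M\cong(\co/\gp)^j$, then the kernel is $\alpha_p^j$. The dual of $A_L$ is $A_{L^\#}$, and if $L\subseteq L^\#$ then the induced isogeny $\lambda_L$ is a polarization. Thus $\lambda_L$ is principal if $L$ is a point, and $\lambda_M$ has kernel $\alpha_p^2$ if $M$ is a line.

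All these polarized varieties have the same $3$-adic Tate module with the same Weil pairing, and we fix a symplectic basis of it. Let $\ca_n$ be the moduli scheme over $k$ of principally polarized abelian threefolds with a symplectic level $3^n$ structure. It is smooth. Let $\omega$ be the determinant of its Hodge bundle. Every point $L$ defines an element $x_n(L)\in\ca_n(k)$. Every $g\in\Lambda_n$ induces an isomorphism $A_L\to A_{gL}$ which respects the polarizations and the level structures.

\begin{lem}\label{lem:onto}
Every superspecial point of $\ca_n$ is of the form $x_n(L)$.
\end{lem}
\begin{proof}
The Hermitian lattices of principally polarized superspecial threefolds form the genus of $\co^3$, see \cite[Section 2]{IKO}. So the superspecial points of $\ca_n$ are parametrized by $\mathbf U(\bq)\backslash\mathbf U(\mathbb A_f)/K_n$, where $K_n$ is the principal congruence subgroup of level $3^n$. The group $\mathbf U$ is simply connected and $\mathbf U(\bq_p)$ is not compact. By strong approximation every double coset has a representative in $\mathbf U(\bq_p)$.
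\end{proof}

The next lemma is the construction of Moret-Bailly \cite{MB}. Its versions in higher dimension are used in \cite{Oort}.

\begin{lem}\label{lem:MB}
For every line $M$ there is a canonical principally polarized abelian scheme $\cx_M$ over a projective line $\bp_M$, with level $3^n$ structures for all $n$, such that
\begin{itemize}
\item there are distinct points $t_L\in\bp_M$, for $L\in P(M)$, whose fibers are the $A_L$ with their polarizations and level structures;
\item the determinant $\omega_M$ of the Hodge bundle of $\cx_M$ has degree $p-1$.
\end{itemize}
\end{lem}
\begin{proof}
The group $\ker\lambda_M\cong\alpha_p^2$ is the Frobenius kernel of a two-dimensional vector group. Let $\bp_M$ be the projective line of this vector group and let $N$ be the tautological line bundle, which has degree $-1$. The Frobenius kernel $H$ of $N$ is a finite flat subgroup scheme of $\ker\lambda_M\times\bp_M$ of order $p$. Put $\cx_M\coloneqq(A_M\times\bp_M)/H$.

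A subgroup scheme of prime order of $\ker\lambda_M$ is isotropic \cite[Section 23]{Mum}. Hence $\lambda_M$ descends to a polarization of $\cx_M$, which is principal for degree reasons. The level structures descend because the isogeny has degree $p$.

For $L\in P(M)$ the kernel of $A_M\to A_L$ is a subgroup of order $p$ of $\ker\lambda_M$, so it is the fiber of $H$ at some point $t_L$. If $L\neq L'$, then $M^\#/M=L/M\oplus L'/M$. So the two kernels are complementary and $t_L\neq t_{L'}$.

To find the degree we compute in two ways the restriction to the zero section of the relative dualizing sheaf of $H$ over $\bp_M$. The group $H$ is the kernel of the flat homomorphism $A_M\times\bp_M\to\cx_M$ of smooth group schemes, and the Hodge bundle of the source is trivial. This gives $\omega_M^{-1}$. It is also the kernel of the flat homomorphism $N\to N^{\otimes p}$. This gives $N^{-1}\otimes N^{\otimes p}$, which has degree $1-p$.
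\end{proof}

\subsection{Modular forms}

Let $\mathcal M_n\coloneqq H^0(\ca_n,\omega^{4})$ be the space of Siegel modular forms mod $p$ of weight $4$ and level $3^n$.

\begin{lem}\label{lem:many}
There is $\kappa>0$ such that $\dim \mathcal M_n\geq\kappa\, 3^{21n}$ for all large $n$.
\end{lem}
\begin{proof}
The scheme $\ca_n$ is the special fiber of a smooth moduli scheme over the Witt vectors of $k$. The sections of $\omega^4$ over this scheme form a finitely generated free module \cite[Chapter V]{FC}, whose reduction mod $p$ injects into $\mathcal M_n$. Its rank is the dimension of the space of complex Siegel modular forms of weight $4$ for the principal congruence subgroup $\Gamma(3^n)$ of $\mathrm{Sp}_6(\bz)$.

Since $4>3$, the group $\mathrm{Sp}_6(\mathbb R)$ has a holomorphic discrete series representation $\pi$ of scalar weight $4$. The above dimension is at least the multiplicity of $\pi$ in $L^2(\Gamma(3^n)\backslash\mathrm{Sp}_6(\mathbb R))$. By Savin's limit multiplicity theorem \cite{Sav}, this multiplicity divided by the covolume of $\Gamma(3^n)$ tends to the formal degree of $\pi$, which is positive. The covolume is a constant multiple of $3^{21n}$.
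\end{proof}

\begin{lem}\label{lem:inj}
A form $F\in\mathcal M_n$ which vanishes at all superspecial points is zero.
\end{lem}
\begin{proof}
Let $E_0$ be an ordinary elliptic curve over $k$ and let $\lambda_0$ be the product polarization of $E_0^3$. Consider the points $(A,\lambda,\eta)$ of $\ca_n$ for which there is an isogeny $\varphi\colon E_0^3\to A$ with $\varphi^*\lambda=2^j\lambda_0$ for some $j$. Chai \cite{Chai} proved that the $2$-power Hecke orbit of an ordinary point is Zariski dense in the moduli space of principally polarized abelian varieties. Each component of $\ca_n$ is finite and surjective over that space, so these points are dense in $\ca_n$. It is therefore enough to show that $F$ vanishes at each of them.

Let $B$ be a connected component of the modular curve of full level $2^j3^n$ over $k$ with a point whose fiber is $E_0$, and let $\ce$ be the universal elliptic curve over $B$. The $2^j3^n$-torsion of $\ce^3$ and its Weil pairing are constant. So $\ker\varphi$ extends to a constant subgroup of $\ce^3$. The quotient by this subgroup has a principal polarization and a level structure which extend $\lambda$ and $\eta$. We obtain a morphism $B\to\ca_n$ whose image contains $(A,\lambda,\eta)$.

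The quotient isogeny has degree prime to $p$. Hence it identifies the Hodge bundles, including those of the semi-abelian extensions over the cusps. By the Koecher principle \cite[Chapter V]{FC}, the pullback of $F$ is then a section of $\omega_\ce^{12}$ on the compactified curve. For the same reason the isogeny identifies the $p$-divisible groups, so the supersingular points of $B$ map to superspecial points. Thus the pullback of $F$ vanishes at all of them.

The Hasse invariant is a section of $\omega_\ce^{p-1}$ with simple zeros, exactly at the supersingular points \cite[Chapter 12]{KM}. So there are $(p-1)\deg\omega_\ce$ such points, and this exceeds $12\deg\omega_\ce$. Therefore the pullback of $F$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:code}]
For every point $L$ choose a non-zero vector $s_L$ in the fourth power of the determinant of the cotangent space of $A_L$. Since $\Lambda_1$ acts freely, we can make this choice $\Lambda_1$-equivariant. For $F\in\mathcal M_n$ define $f_F$ by $F(x_n(L))=f_F(L)s_L$. This function is $\Lambda_n$-invariant. Put $C_n\coloneqq\{f_F\colon F\in\mathcal M_n\}$. By Lemmas \ref{lem:onto} and \ref{lem:inj} the map $F\mapsto f_F$ is injective, so Lemma \ref{lem:many} gives (1).

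Let $R_M$ be the image of $H^0(\bp_M,\omega_M^4)$ under evaluation at the points $t_L$ in the bases $s_L$. Pulling back $F$ along the classifying map $\bp_M\to\ca_n$ gives (2). The bundle $\omega_M^4$ has degree $4(p-1)=w-2$, which is less than $p^2+1$, and this gives (3). Finally, every $g\in\Lambda_1$ induces an isomorphism of abelian schemes $\cx_M\to\cx_{gM}$ which extends the isomorphisms $A_L\to A_{gL}$. This gives (4).
\end{proof}

\section{Codes on covers of finite graphs}

We now transfer Theorem \ref{thm:code} from the graph $Y_1$ to any finite graph with suitable degrees.

\begin{dfn}
A \defin{Tanner graph} is a locally finite bipartite graph $W$, possibly with multiple edges, with a sign $\eps(e)=\pm1$ on every edge. The vertices of the two kinds are called \textit{variables} and \textit{checks}. We write $v_e$ for the variable of the edge $e$. The \defin{code} $C(W)$ is the space of $\fp$-valued functions $f$ on the variables such that
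\[\sum_{e\ni z}\eps(e)f(v_e)=0\quad\text{for every check }z.\]
We say that $W$ is \defin{$p$-admissible} if every variable has degree between $1$ and $p^3+1$ and every check has degree between $w$ and $p^2+1$.
\end{dfn}

A cover $W'$ of $W$ is again a Tanner graph, and pulling back embeds $C(W)$ in $C(W')$.

\begin{prop}\label{prop:graph}
Let $W$ be a finite connected $p$-admissible Tanner graph. Then there are a finite index subgroup $H_0\leq\pi_1(W)$, a residual chain $\{N_n\}_n$ of $H_0$ and $\kappa_0>0$ such that the covers $W_n$ associated with the $N_n$ satisfy
\[\dim C(W_n)\geq\kappa_0\,[H_0:N_n]\quad\text{for every }n.\]
\end{prop}
\begin{proof}
Regard the points of $Y_1$ as variables and its lines as checks. We first build a finite cover $V\to W$ with a locally injective and surjective map $V\to Y_1$ which preserves the kinds of the vertices.

Let $v$ be a vertex of $W$ and $y$ a vertex of $Y_1$ of the same kind. By admissibility there are injections $\iota$ from the edges at $v$ to the edges at $y$. The number $a_v\geq1$ of injections which send a given edge to a given edge depends only on $v$. Let $a$ be a common multiple of all the $a_v$. As vertices of $V$ take $a/a_v$ copies of each triple $(v,y,\iota)$. For every edge $e$ of $W$ and every edge $e'$ of $Y_1$, exactly $a$ variables and $a$ checks of $V$ satisfy $\iota(e)=e'$. Join them by a perfect matching, and map the new edges to $e$ and to $e'$. The graph $V$ has the required properties.

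The edges at a check $z$ of $V$ correspond to a set $S$ of at least $w$ points of a line $M$, well defined up to $\Lambda_1$. By Theorem \ref{thm:code}(3), any $w$ coordinates of $R_M$ satisfy a linear relation with no zero coefficient. Since $k$ is infinite, a generic combination of these relations has support exactly $S$. Let $\theta(e)\in k^\times$, for $e\ni z$, be its coefficients. Put $V_n\coloneqq V\times_{Y_1}Y_n$ and lift $\theta$ to it. By parts (2) and (4) of the theorem, the pullback to $V_n$ of any $f\in C_n$ satisfies
\[\sum_{e\ni z}\theta(e)f(v_e)=0\quad\text{for every check $z$ of $V_n$}.\]

Orient the edges from checks to variables and view $\theta/\eps$ as a $k^\times$-valued $1$-cocycle on $V$. Finitely generated subgroups of $k^\times$ are finite. So, after replacing $V$ by a finite cover, there is a $k^\times$-valued function $b$ on the vertices with $\theta(e)/\eps(e)=b(v_e)/b(z)$ whenever $e\ni z$. Then $f\mapsto bf$ maps $C_n$ into $C(V_n)\otimes k$. This map is injective because $V_n\to Y_n$ is onto. Thus $\dim C(V_n)\geq\kappa[\Lambda_1:\Lambda_n]$ for large $n$.

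The graph $V$ has finitely many components. So there are a component $V^0$ and $\kappa_0>0$ such that
\[\dim C(V^0\times_{Y_1}Y_n)\geq\kappa_0\,[\Lambda_1:\Lambda_n]\]
for infinitely many $n$, and we keep only these $n$. Put $H_0\coloneqq\pi_1(V^0)$. A locally injective map of graphs is injective on fundamental groups, so $H_0$ embeds in $\pi_1(Y_1)=\Lambda_1$. Hence the groups $N_n\coloneqq H_0\cap\Lambda_n$ form a residual chain of $H_0$. Finally, $V^0\times_{Y_1}Y_n$ is a disjoint union of $[\Lambda_1:\Lambda_n]/[H_0:N_n]$ copies of $W_n$, and the estimate follows.
\end{proof}

\section{Branched walls}

Let $Z$ be a combinatorial $2$-complex with oriented edges and $2$-cells. A \textit{side} of a $2$-cell is an edge of the polygon along which it is attached. Every side maps to an edge of $Z$.

\begin{dfn}
A \defin{branched wall} in $Z$ consists of a set $S$ of edges and a partition into \textit{blocks} of the set of all sides which map to $S$, such that each block is contained in one $2$-cell. Its Tanner graph $W$ has $S$ as set of variables and the blocks as checks. Every side in a block gives an edge of $W$ from this block to the image of the side. Its sign records whether the side maps to its image preserving the orientation.
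\end{dfn}

We use the same letter for a branched wall and its Tanner graph. There is a natural map $W\to Z$, which sends variables to midpoints of edges and checks to centers of $2$-cells. If $Z'\to Z$ is a cover, then $W'\coloneqq W\times_ZZ'$ is a branched wall in $Z'$. Every element of $C(W')$, extended by zero, is a $1$-cocycle on $Z'$. Indeed its sum around a $2$-cell is a sum over blocks, and each block contributes zero.

A subgroup $H\leq\Gamma$ is \textit{malnormal} if $H\cap gHg^{-1}$ is trivial for every $g\notin H$. By \textit{virtually special} we always mean virtually compact special in the sense of \cite{HW}.

\begin{thm}\label{thm:criterion}
Let $Z$ be a finite connected $2$-complex whose fundamental group $\Gamma$ is torsion free, hyperbolic and virtually special. Let $W$ be a connected $p$-admissible branched wall in $Z$ with set of edges $S$. Assume that
\begin{itemize}
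\item the map $\pi_1(W)\to\Gamma$ is injective, and its image $H$ is quasiconvex and malnormal;
\item if the edges lying over $S$ are deleted from the $1$-skeleton of the universal cover of $Z$, then all components of the remaining graph are infinite.
\end{itemize}
Then $\Gamma$ has a $p$-linear chain.
\end{thm}

We will use the following known results. Virtually special groups are residually finite, and quasiconvex subgroups of hyperbolic virtually special groups are separable \cite{HW}. Next, let $H_0$ be a malnormal quasiconvex subgroup of a hyperbolic virtually special group $\Gamma_0$. For a finite index normal subgroup $N$ of $H_0$, write $\Gamma_0(N)$ for the quotient of $\Gamma_0$ by the normal closure of $N$.
\begin{itemize}
\item \textit{Malnormal special quotient theorem} \cite{Wis21,AGM}. There is a finite index normal subgroup $\dot H$ of $H_0$ such that $\Gamma_0(N)$ is virtually special whenever $N\leq\dot H$.
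\item \textit{Dehn filling theorem} \cite{Osi,GM}. For every $g\in\Gamma_0\setminus\{1\}$ there is a finite subset of $H_0\setminus\{1\}$ such that, if $N$ avoids it, then $H_0/N$ embeds in $\Gamma_0(N)$ and $g$ has non-trivial image in $\Gamma_0(N)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Take $H_0\leq H$ and $\{N_n\}_n$ from Proposition \ref{prop:graph}. The group $H_0$ is quasiconvex, hence separable. So there is a finite index subgroup $\Gamma_0\leq\Gamma$ with $\Gamma_0\cap H=H_0$. Then $H_0$ is malnormal in $\Gamma_0$. Replace every $N_n$ by $N_n\cap\dot H$. This multiplies the index by a bounded factor and does not decrease the dimension of the code. So the conclusion of Proposition \ref{prop:graph} still holds, with a smaller $\kappa_0$.

Enumerate the non-trivial elements $g_1,g_2,\ldots$ of $\Gamma_0$. After passing to a subsequence of $\{N_n\}_n$ we can assume that $H_0/N_n$ embeds in $\Gamma_0(N_n)$ and that $g_n$ survives in it. This group is residually finite, so it has a finite quotient with the same two properties. Let $K_n\leq\Gamma_0$ be the kernel of the map to this quotient and put $\Gamma_n\coloneqq K_1\cap\dots\cap K_n$. Then $\{\Gamma_n\}_n$ is a residual chain of $\Gamma_0$ and
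\[\Gamma_n\cap H=N_n.\]

Let $Z_n$ be the cover of $Z$ associated with $\Gamma_n$ and let $S_n$ be the set of its edges over $S$. The components of $W\times_ZZ_n$ correspond to the double cosets $\Gamma_ngH$. If $g\in\Gamma_0$, then the corresponding component is the cover of $W$ with group $H\cap g^{-1}\Gamma_ng=N_n$, that is, $W_n$. The number of these components is
\[|\Gamma_n\backslash\Gamma_0/H_0|=[\Gamma_0:\Gamma_n]/[H_0:N_n].\]
Therefore the $\fp$-valued $1$-cocycles of $Z_n$ supported on $S_n$ form a space of dimension at least $\kappa_0[\Gamma_0:\Gamma_n]$.

If such a cocycle is the coboundary of a function $u$, then $u$ is constant on each component of the graph $Z_n^{(1)}\setminus S_n$. Let $\nu_n$ be the number of these components. We get
\[b_1(\Gamma_n;\fp)\geq\kappa_0[\Gamma_0:\Gamma_n]-\nu_n.\]
Fix $R$. Since $\{\Gamma_n\}_n$ is a residual chain of $\Gamma_0$, for large $n$ every ball of radius $R$ in the $1$-skeleton of the universal cover embeds in $Z_n$. By the second assumption, every component of $Z_n^{(1)}\setminus S_n$ then has at least $R$ vertices. Hence $\nu_n/[\Gamma:\Gamma_n]\to0$, and the theorem follows.
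\end{proof}

The chains with the opposite behavior come from virtual fibering.

\begin{lem}\label{lem:cheap}
Let $\Gamma$ be an infinite virtually special group with $\beta_1(\Gamma)=0$. Then $\Gamma$ has a residual chain $\{\Delta_n\}_n$ with $d(\Delta_n)/[\Gamma:\Delta_n]\to0$. Every finite index subgroup of $\Gamma$ contains $\Delta_n$ for large $n$.
\end{lem}
\begin{proof}
The group $\Gamma$ is virtually residually finite rationally solvable (RFRS) \cite{Ago08,HW}. Kielak \cite{Kie} proved that an infinite finitely generated virtually RFRS group with $\beta_1=0$ has a finite index subgroup which maps onto $\bz$ with finitely generated kernel. The preimages of the subgroups $j\bz$ have bounded rank and unbounded index. By Schreier's inequality, the ratio $(d(\Delta)-1)/[\Gamma:\Delta]$ does not increase when $\Delta$ is replaced by a finite index subgroup. So we can take for $\Delta_n$ the intersection of all subgroups of index at most $n$.
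\end{proof}

\section{Fuchsian buildings}

Let $r\geq5$, and for $i\in\bz/r$ let $G_i$ be a cyclic group of order $q_i\geq3$. Let $\Gamma$ be the free product of the $G_i$ modulo the relations $[G_i,G_{i+1}]=1$. The associated right-angled Fuchsian building $X$ is the $2$-complex with an $r$-gon for every $\gamma\in\Gamma$, an edge of type $i$ for every coset $\gamma G_i$, and a vertex for every coset $\gamma(G_i\times G_{i+1})$. Incidence is given by inclusion. Thus an edge of type $i$ lies in $q_i$ polygons.

If the polygons are regular right-angled hyperbolic $r$-gons, then $X$ is CAT$(-1)$, and it can be subdivided into a CAT$(0)$ square complex \cite{Bou,Dav}. So $\Gamma$ is hyperbolic, and it is virtually special by Agol's theorem \cite{Ago13}. The kernel $\Gamma^\flat$ of $\Gamma\to\prod_iG_i$ acts freely on $X$ and is torsion free.

\begin{prop}\label{prop:building}
If $r\geq 12p-6$ and $q_i\leq p^3+1$ for every $i$, then $\Gamma^\flat$ has a $p$-linear chain.
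\end{prop}
\begin{proof}
Since $r\geq3w$, there is a set $A\subseteq\bz/r$ of $w$ elements at mutual cyclic distance at least $3$. The subgroup $\Gamma_A$ generated by the $G_i$ with $i\in A$ is their free product. It is a retract of $\Gamma$, so it is quasiconvex.

Consider the branched wall in $X$ formed by the edges with type in $A$, with one block in each polygon. It is $p$-admissible. Its components correspond to the cosets of $\Gamma_A$, and each of them is a Bass--Serre tree of this free product. Let $W$ be the image in $Z\coloneqq\Gamma^\flat\backslash X$ of the component of the identity. Then $\pi_1(W)$ embeds in $\Gamma^\flat$ as the quasiconvex subgroup $H\coloneqq\Gamma^\flat\cap\Gamma_A$.

For malnormality it is enough to show that $\Gamma_A\cap g\Gamma_Ag^{-1}$ is finite for $g\notin\Gamma_A$. We use the normal form theorem for graph products \cite{Gre}: two reduced words represent the same element only if they differ by exchanges of neighboring syllables of adjacent types. We can assume that $g$ has minimal length in $\Gamma_Ag\Gamma_A$. Then no reduced word for $g$ begins or ends with a syllable whose type is in $A$. Fix such a word and let $j\notin A$ be the type of its first syllable. Suppose that $ag=ga'$, where $a,a'$ are reduced words in $\Gamma_A$. Both sides are reduced and the right side begins with a syllable of type $j$. So every syllable of $a$ has type adjacent to $j$. At most one $i\in A$ is adjacent to $j$, so $a$ is trivial or lies in the finite group $G_i$.

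Finally, every vertex of $X$ lies on an edge of some type $j\notin A$. The components of the graph formed by the edges of type $j$ are copies of the Bass--Serre tree of $G_{j-1}*G_{j+1}$, so they are infinite. Thus Theorem \ref{thm:criterion} applies.
\end{proof}

The Euler characteristic of $\Gamma$ is
\[\chi(\Gamma)=1-\sum_i\frac1{q_i}+\sum_i\frac1{q_iq_{i+1}}.\]
The next lemma is a special case of the computations in \cite{DDJO}. We include the short proof.

\begin{lem}\label{lem:l2}
If $\chi(\Gamma)=0$, then $\beta_i(\Gamma)=0$ for every $i$.
\end{lem}
\begin{proof}
Since $\beta_0(\Gamma)=0$ and $X$ is contractible of dimension $2$, it is enough to show that $X$ has no non-zero $\ell^2$ $2$-cycle. Such a cycle is a function $f\in\ell^2(\Gamma)$ whose sum over each coset $\gamma G_i$ is zero.

Let $\mathcal W$ be the right-angled Coxeter group of the $r$-gon, with generators $s_i$. Let $\rho\colon\Gamma\to\mathcal W$ replace each syllable of type $i$ in a reduced word by $s_i$. For a reduced word $u=s_{i_1}\cdots s_{i_j}$, the fiber $\rho^{-1}(u)$ has $n_u=\prod_a(q_{i_a}-1)$ elements. Let $F(u)$ be the sum of $f$ over this fiber. The set $\rho^{-1}(u)\cup\rho^{-1}(us_i)$ is a union of cosets of $G_i$, so $F(us_i)=-F(u)$. By the Cauchy--Schwarz inequality
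\[\|f\|^2\geq|f(1)|^2\sum_{u\in\mathcal W}n_u^{-1}.\]
The last sum is the growth series of $\mathcal W$ evaluated at $t_i=1/(q_i-1)<1$. As a power series, its inverse is
\[1-\sum_i\frac{t_i}{1+t_i}+\sum_i\frac{t_it_{i+1}}{(1+t_i)(1+t_{i+1})},\]
see \cite[Chapter 17]{Dav}. At our values of $t_i$ this series converges absolutely to $\chi(\Gamma)=0$. So the growth series diverges and $f(1)=0$. The same holds for every translate of $f$.
\end{proof}

The building $X_q$ of the introduction is the case where $r=q$ is even and the $q_i$ are alternately $q$ and $q-2$. Then
\[\chi(\Gamma)=1-\frac12-\frac{q}{2(q-2)}+\frac1{q-2}=0.\]

\begin{thm}\label{thm:building}
Let $q\geq198$ be even and let $G$ be the group of type preserving automorphisms of $X_q$. Then $G$ is simple and compactly generated, and $\beta_i(G)=0$ for every $i$. There is a prime $p\geq17$ with $12p-6\leq q\leq p^3+1$. For every such prime, $G$ has nested, nowhere thin Farber sequences $\{\Gamma_n\}_n$ and $\{\Delta_n\}_n$ of torsion free cocompact lattices with
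\[\liminf_n\frac{b_1(\Gamma_n;\fp)}{\covol(\Gamma_n)}>0\qquad\text{and}\qquad\lim_n\frac{d(\Delta_n)}{\covol(\Delta_n)}=0.\]
\end{thm}
\begin{proof}
The building is thick, semi-regular, irreducible and non-spherical, so $G$ is simple by \cite{Cap}. The group $\Gamma$ is a cocompact lattice of $G$, so $G$ is compactly generated and unimodular. By \cite{KPV} and Lemma \ref{lem:l2} we have $\beta_i(G)=\beta_i(\Gamma)/\covol(\Gamma)=0$.

Let $p$ be the largest prime with $12p-6\leq q$. Then $p\geq17$, and Bertrand's postulate gives $q<24p\leq p^3+1$.

For any prime as in the statement, take $\{\Gamma_n\}_n$ from Proposition \ref{prop:building}, and take $\{\Delta_n\}_n$ from Lemma \ref{lem:cheap} applied to $\Gamma^\flat$. The two estimates hold because the covolume is proportional to the index. The stabilizer of a polygon is a compact open subgroup of $G$, and it meets every torsion free lattice trivially. So both sequences are nowhere thin. Each of them is a residual chain of a torsion free cocompact lattice, so the injectivity radii of the corresponding quotients of $X_q$ tend to infinity. Hence for every $U$ all cosets are $U$-thick when $n$ is large, and both sequences are Farber.
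\end{proof}

\begin{crl}\label{crl:fbc}
For every prime $p\geq17$ there are a hyperbolic group $\Phi=F\rtimes\bz$, with $F$ free of finite rank, and a residual chain $\{\Phi_n\}_n$ of $\Phi$ with $\liminf_nb_1(\Phi_n;\fp)/[\Phi:\Phi_n]>0$.
\end{crl}
\begin{proof}
Take $q=12p-6$. Let $\{\Gamma_n\}_n$ be the chain of Proposition \ref{prop:building}, which is a residual chain of a finite index subgroup $\Gamma_0\leq\Gamma^\flat$. The group $\Gamma_0$ is virtually RFRS, has a finite two-dimensional classifying space, and has vanishing $\ell^2$-Betti numbers. By Fisher's extension of Kielak's theorem \cite{Fis}, some finite index subgroup $\Phi\leq\Gamma_0$ maps onto $\bz$ with a kernel $F$ of type $\mathrm{FP}_2(\bq)$. By Fel'dman's theorem \cite{Fel}, the rational cohomological dimension of $F$ is one less than that of $\Phi$, so it is at most $1$. Since $F$ is torsion free and finitely generated, it is free of finite rank \cite{Dun}.

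Put $\Phi_n\coloneqq\Phi\cap\Gamma_n$. This group has index at most $[\Gamma_0:\Phi]$ in $\Gamma_n$. So the kernel of the restriction map $H^1(\Gamma_n;\fp)\to H^1(\Phi_n;\fp)$ has bounded dimension, and the claim follows.
\end{proof}

\begin{rmk}
By the theorem of Ab\'ert and Nikolov \cite{AbN}, the profinite actions defined by the two chains of Theorem \ref{thm:building} have cost greater than $1$ and equal to $1$ respectively. Inducing them to $G$ shows that $G$ does not have fixed price in the sense of \cite{Car}.
\end{rmk}

\section{Small cancellation groups}

Let $\Gamma=\langle x,y\mid r_1,\ldots,r_m\rangle$, where $m\geq1$ and the $r_i$ are cyclically reduced words of length $\ell$. We assume that the following conditions hold for some integer $c$ with $1\leq c\leq\ell/100$.
\begin{itemize}
\item[(a)] No word of length $c+1$ occurs at two different places in the cyclic words $r_i^{\pm1}$.
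\item[(b)] Each cyclic word $r_i$ is cut into arcs of length at most $\ell/20$, each of which contains at least $200c^2w^2$ occurrences of $x^{\pm1}$.
\item[(c)] $m\ell\leq p^3+1$.
\end{itemize}
By (a) the presentation satisfies $C'(1/20)$ and no relator is a proper power. So $\Gamma$ is torsion free and hyperbolic, and it is virtually special by \cite{Wis04} and \cite{Ago13}.

\begin{prop}\label{prop:sc}
Under these assumptions $\Gamma$ has a $p$-linear chain.
\end{prop}

We will construct a branched wall in the presentation complex $Z$ whose only edge is $x$.

\subsection{The blocks}

Distances between letters of a relator are measured along the cyclic word.

\begin{lem}\label{lem:blocks}
The occurrences of $x^{\pm1}$ in the relators can be partitioned into blocks, each contained in one arc and of size between $w$ and $2w$, so that
\begin{itemize}
\item[(i)] two elements of one block are at distance greater than $6c$;
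\item[(ii)] for two different blocks $\beta,\beta'$ of one relator, at most one pair in $\beta\times\beta'$ is at distance at most $3c$.
\end{itemize}
\end{lem}
\begin{proof}
Call two letters \textit{close} if their distance is at most $3c$. We can treat each arc separately. Indeed, letters of two different arcs can be close only near a common endpoint of these arcs, and there is at most one such endpoint. So (i) implies (ii) for blocks in different arcs.

Suppose that some disjoint blocks in an arc satisfy (i) and (ii), and let $u$ be an unused occurrence. By (i), $u$ is close to at most one element of each block. So we can add $u$ to a block $\beta$ unless
\begin{itemize}
\item[$(*)$] $u$ is within $6c$ of an element of $\beta$, or some other block contains both an element close to $u$ and an element close to $\beta$.
\end{itemize}

Choose a maximal family of disjoint blocks of size $w$ satisfying (i) and (ii). If we build a further block one element at a time, then at each step $(*)$ excludes at most
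\[13cw+6cw\cdot w\cdot6c\leq49c^2w^2\]
occurrences. By maximality, at most $49c^2w^2$ occurrences are unused. By (b) there are therefore at least $151c^2w$ blocks.

Now add the unused occurrences one at a time to blocks of size less than $2w$. For a given $u$, condition $(*)$ excludes at most $12c+6c\cdot2w\cdot6c\leq84c^2w$ blocks. At most $49c^2w$ blocks have reached size $2w$. So some block is always available.
\end{proof}

These blocks define a connected branched wall $W$ in $Z$. It is $p$-admissible by (c) and because $2w\leq p^2+1$.

\subsection{The geometry of the wall}

Let $X$ be the universal cover of $Z$, and call its $2$-cells faces. By Greendlinger's lemma \cite[Theorem V.4.4]{LS}, every non-trivial closed reduced edge path in $X$ has a subpath of length greater than $0.85\ell$ which runs along a face. In particular the boundary of each face is an embedded cycle. By (a), a path of length greater than $c$ runs along at most one face. We call a reduced path \defin{straight} if none of its subpaths of length greater than $\ell/10$ runs along a face.

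\begin{lem}\label{lem:straight}
A straight edge path is the unique geodesic between its endpoints. If a non-trivial element $h\in\Gamma$ translates two bi-infinite straight paths, then they coincide.
\end{lem}
\begin{proof}
A geodesic runs along a face for length at most $\ell/2$. Suppose that $u$ is straight and that $v\neq u$ is a geodesic with the same endpoints. After removing their common terminal segment, $uv^{-1}$ is a non-trivial closed reduced path. It runs along a face for length at most $\ell/10+\ell/2$, which contradicts Greendlinger's lemma.

For the second claim, suppose first that the two paths have a common vertex $z$. Then they both contain every $h^nz$, so they coincide by the first claim. Otherwise let $v$ be a shortest path from one to the other. For large $n$ we get a closed reduced path $u\cdot(h^nv)\cdot u'^{-1}\cdot v^{-1}$, where $u$ and $u'$ are segments of the two paths of length greater than $\ell$. It runs along a face for length at most $\ell/10+\ell/2+\ell/10$, which is again impossible.
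\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sc}]
We check the hypotheses of Theorem \ref{thm:criterion}. The element $y$ has infinite order, so every vertex of $X$ lies on an infinite path which contains no edge labeled $x$.

Put $\widetilde W\coloneqq W\times_ZX$ and consider a non-backtracking path
\[\ldots,\ e_0,\ (f_1,\beta_1),\ e_1,\ (f_2,\beta_2),\ e_2,\ \ldots\]
in $\widetilde W$. Here the $e_j$ are edges of $X$, and $\beta_j$ is a block of the face $f_j$ containing the two different edges $e_{j-1}$ and $e_j$. We have $f_j\neq f_{j+1}$ because boundaries of faces are embedded. Let $\sigma_j$ be the short arc of $\partial f_j$ from the midpoint of $e_{j-1}$ to the midpoint of $e_j$. Its length is greater than $6c$ and at most $\ell/20$. When we concatenate the $\sigma_j$ and remove backtracking, each of them loses length at most $c$ at each end. What remains of $\sigma_j$ is a segment $\tau_j$ of length greater than $4c$.

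A face which runs along $\tau_j$ for length greater than $c$ must be $f_j$. So no face does this for two consecutive segments. It follows that the reduced path $\cdots\tau_1\tau_2\cdots$ runs along any face for length at most $\ell/20+2c$. Hence it is straight, and by Lemma \ref{lem:straight} it is a geodesic, apart from half-edges at its ends if it is finite.

In particular $\widetilde W$ has no cycles, so $\pi_1(W)\to\Gamma$ is injective. Its image $H$ is the stabilizer of a component $\Theta$ of $\widetilde W$, and $H$ acts cocompactly on $\Theta$. Any two variables of $\Theta$ have endpoints joined by a geodesic which runs along faces crossed by $\Theta$. So $H$ is quasiconvex.

It remains to prove malnormality. Suppose that $h\neq1$ stabilizes two components $\Theta$ and $\Theta'$. It acts freely on these trees, so it has an axis in each. The axes give two straight paths $\cdots\tau_1\tau_2\cdots$ and $\cdots\tau'_1\tau'_2\cdots$, which we orient in the direction of translation. They coincide by Lemma \ref{lem:straight}.

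Let $b_j$ be the point where $\tau_j$ meets $\tau_{j+1}$, and define $b'_j$ in the same way. Every $b_j$ is within $c$ of some $b'_i$, since otherwise one face $f'_i$ would run along both $\tau_j$ and $\tau_{j+1}$ for length greater than $c$. The same holds with the roles exchanged. Consecutive points of either sequence are more than $4c$ apart. So, after shifting the indices, $b_j$ is within $c$ of $b'_j$ for every $j$.

Then $\tau_1$ and $\tau'_1$ overlap for length greater than $2c$, and so $f_1=f'_1$. Along the boundary of this face, $e_0$ is within $3c$ of $e'_0$ and $e_1$ is within $3c$ of $e'_1$. Since $e_0\neq e_1$, condition (ii) of Lemma \ref{lem:blocks} forces $\beta_1=\beta'_1$. Thus $\Theta$ and $\Theta'$ have a common check, and $\Theta=\Theta'$. This shows that $H$ is malnormal.
\end{proof}

\subsection{Generic groups}

\begin{thm}\label{thm:generic}
Fix $m\geq1$, and let $r_1,\ldots,r_m$ be independent uniformly random cyclically reduced words of length $\ell$ in $x,y$. With probability tending to $1$ as $\ell\to\infty$, the group $\Gamma=\langle x,y\mid r_1,\ldots,r_m\rangle$ has the following properties.
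\begin{itemize}
\item $\beta_1(\Gamma)=0$, and $\Gamma$ has a residual chain with $d(\Delta_n)/[\Gamma:\Delta_n]\to0$.
\item $\Gamma$ has a $p$-linear chain for every prime $p$ between $\ell^{0.34}$ and $\ell^{0.49}$.
\end{itemize}
\end{thm}
\begin{proof}
Put $c\coloneqq\lceil(\log\ell)^2\rceil$. The probability that two given places in the relators and their inverses carry the same word of length $c+1$ is exponentially small in $c$. There are at most $(2m\ell)^2$ pairs of places, so (a) holds with probability tending to $1$. Cut each relator into $30$ arcs of almost equal length. By the law of large numbers, with probability tending to $1$ each arc contains at least $\ell/100$ occurrences of $x^{\pm1}$.

Assume that both events occur and that $\ell$ is large. For every prime $p$ in the given range we have $p\geq17$, $200c^2w^2\leq\ell/100$ and $m\ell\leq p^3$. So Proposition \ref{prop:sc} gives the second property.

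In the $\ell^2$-chain complex of $X$, the space of $1$-cycles has von Neumann dimension $1$. It contains the non-zero boundary of a face, so $\beta_1(\Gamma)<1$. The $\ell^2$-Betti numbers of a torsion free virtually special group are integers, by Schreve's theorem on the Atiyah conjecture \cite{Sch}. Hence $\beta_1(\Gamma)=0$, and Lemma \ref{lem:cheap} gives the chain $\{\Delta_n\}_n$.
\end{proof}

\end{document}
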